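\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\etop}{\mathrm{e}_{\mathrm{top}}}
\newcommand{\ealg}{\mathrm{e}_{\mathrm{alg}}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\two}{\rightrightarrows}

\begin{document}

\title{A Lehmer Gap for the Entropy of Mapping Classes\\ Acting on Character Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a pseudo-Anosov mapping class without interior singularities acts on the $SU(2)$ character variety with topological entropy at least $c$, where $c>0$ is an absolute constant, independent of the surface. The same holds for every compact connected non-abelian Lie group. For the group $U(1)$, a gap of this kind is equivalent to Lehmer's conjecture. The algebraic entropy of these actions is the logarithm of the dilatation, and has no such gap.
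\end{abstract}

\section{Introduction}

Let $S$ be a compact connected oriented surface with nonempty boundary and $\chi(S)<0$, and let $\pi=\pi_1(S)$. We write $\Mod(S)$ for its \textit{mapping class group}, whose elements preserve orientation and may permute the boundary components. For a compact Lie group $K$, the \textit{character variety} $\X(S,K)=\mathrm{Hom}(\pi,K)/K$ is a compact space on which $\Mod(S)$ acts. Let $\etop(f,K)$ be the topological entropy of the action of $f\in\Mod(S)$.

Hadari \cite{Had} calculated the algebraic entropy $\ealg(f)$ of this action for $SU(2)$ and other classical groups. If $f$ is pseudo-Anosov with dilatation $\lambda$, then $\ealg(f)=\log\lambda$. Algebraic entropy is intended as an approximation of topological entropy, and dilatations come arbitrarily close to $1$ on large surfaces. This raises the question of whether the topological entropy can be positive and arbitrarily small.

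For $K=U(1)$ the question is a famous one. In that case the character variety is a torus, and $\etop(f,U(1))$ is the logarithm of the Mahler measure of the characteristic polynomial of $f$ on $H_1(S)$. Lehmer's conjecture \cite{Leh} is equivalent to the assertion that, for pseudo-Anosov classes, this number is either zero or at least an absolute constant (see \cite{SW}). To our knowledge the conjecture is open. Dobrowolski's bound \cite{Dob} tends to zero as the surface grows.

We prove the non-abelian version. Call a pseudo-Anosov class \textit{fully punctured} if its invariant foliations have no singularities in the interior of $S$. Every pseudo-Anosov class becomes fully punctured when its singularities are removed. This does not change the Mahler measure, so for $U(1)$ the fully punctured classes contain the whole of Lehmer's problem. Let $t(f)$ be the least number of flips needed to pass from some ideal triangulation of the interior of $S$ to its image under $f$.

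\begin{theorem}
There are absolute constants $c_1,c_2>0$ such that for every surface $S$ as above and every fully punctured pseudo-Anosov class $f\in\Mod(S)$,
$$c_1\le \etop(f,SU(2))\le c_2\,t(f).$$
Moreover, $\etop(f,K)\ge c_1$ for every compact Lie group $K$ whose identity component is non-abelian.
\end{theorem}

The substance of the theorem is the lower bound. The upper bound shows that a constant is the correct order of magnitude. Indeed, suppose that the mapping torus of $f$ has first Betti number at least two. The monodromies of the fibrations in its fibered cone are fully punctured, and their dilatations accumulate at $1$ \cite{McM}. They share one veering triangulation \cite{Agol,MT}, so $t$ is bounded on them. In such a family $\ealg$ tends to zero, while $\etop$ stays between two positive constants.

Topological entropy on character varieties was calculated by Fried for the one-holed torus \cite{Fri} and by Cantat and Loray for the four-holed sphere \cite{CL}. In both cases the answer is $\log\lambda$. On larger surfaces, invariant tori of representations give lower bounds by Mahler measures (see \cite{Fri,Ver}), so a uniform bound by that route runs into Lehmer's problem. Smith \cite{Smi} and Daemi and Scaduto \cite{DaS} used Floer homology to prove faithfulness results for mapping class group actions on moduli spaces of flat connections. The growth of Floer homology for a pair of curves recovers $\lambda$ \cite{DHKK}. Breuillard's height gap theorem \cite{Bre} is a different non-abelian analogue of Lehmer's conjecture.

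Our proof takes a horseshoe for a power $f^m$ and runs many of its translates $f^j$, $0\le j<m$, simultaneously. One translate contributes only $(\log2)/m$ to the entropy, so we need a definite fraction of them to contribute independently. In sutured Floer homology two translates can interfere only through a flat rectangle without singularities. The main step is to show that, for a suitably minimal horseshoe, such rectangles occur for a bounded number of time shifts. The passage from Floer homology to entropy uses the recent preprint \cite{Iso}, which identifies sutured instanton homology with sutured Heegaard Floer homology. Our constant $c_1$ is effective but extremely small. We do not prove a gap for closed surfaces, or in the presence of interior singularities.

In Section 2 we introduce the horseshoes that we need, which we call scaffolds, and give two ways of building them. In Section 3 we bound the number of interfering shifts. In Section 4 we relate Floer homology to the action on the character variety. Section 5 contains the proofs of the two inequalities in Theorem 1.

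\section{The leaf space of a mapping class}

\paragraph{The flat structure.} Fix a fully punctured pseudo-Anosov class $f$ with dilatation $\lambda$. We refer to \cite{FM} for background. Identify the interior $S^\circ$ of $S$ with a punctured closed surface. It carries a flat metric without singular points, with horizontal and vertical foliations, and $f$ is represented by a map $\phi$ with derivative $\pm\,\mathrm{diag}(\lambda^{-1},\lambda)$. No leaf is closed, and a half-leaf that does not end at a puncture is dense. Periodic points are dense. A leaf contains at most one periodic point, and a separatrix (a leaf ending at a puncture) contains none.

Let $U$ be the universal cover of $S^\circ$, and let $\Gamma$ be the group of all lifts to $U$ of powers of $\phi$. A lift $g$ of $\phi^j$ has \textit{degree} $\deg g=j$. The kernel of $\deg$ is the free group $\pi$.

\paragraph{Segments.} A \textit{segment} is the set of vertical leaves of $U$ that meet a given compact nondegenerate horizontal arc. We call these leaves the \textit{points} of the segment. The developing map $U\to\mathbb R^2$ assigns an abscissa to each vertical leaf and identifies each segment with an interval of $\mathbb R$. An element $g\in\Gamma$ maps segments to segments, and acts on abscissas by an affine map of slope $\pm\lambda^{-\deg g}$. We call $g$ \textit{increasing} if this slope is positive.

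An element that fixes a segment pointwise is trivial. Indeed, it has degree zero and preserves a leaf, and $S^\circ$ has no closed leaves.

A \textit{loop} on a segment $I$ is an element $g\ne1$ with $gI\subset I$. A loop has positive degree, since otherwise $g^2$ would fix $I$ pointwise and $\pi$ is torsion free. So it has a unique fixed point in $I$.

We write $I\two J$ if there are two elements of $\Gamma$ that map $I$ into $J$ and agree at no point of $I$. We say that $I\two J$ \textit{in degree at most $p$} if both can be taken of degree at most $p$. If $J\subset I$, then the two elements are loops on $I$ with different fixed points.

\paragraph{Definition.} Put $\theta=\sqrt{0.99}$. Consider nested segments
$$G=G_0\supset G_1\supset\dots\supset G_5\supset C.$$
Let $G_k^-$ and $G_k^+$ be the closed, possibly degenerate, parts of $G_k$ to the left and to the right of $C$. We call $G_k^\pm$ the \textit{sides} of $G_k$, and $C\cup G_k^\pm$ its \textit{halves}. A \textit{scaffold} consists of such segments together with the following elements of $\Gamma$.
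\begin{enumerate}
\item Two loops $g_0,g_1$ on $G$ with different fixed points, such that $g_iG\subset G_5$, $g_iC\subset C$ and $\lambda^{-\deg g_i}\le\theta$.
\item For $1\le k\le5$ and each sign, two elements, called \textit{switches}, which realize
$$C\cup G_k^{\pm}\two G_{k-1}^{\mp}.$$
\end{enumerate}
The \textit{cost} of the scaffold is $\max(\deg g_0,\deg g_1)+4\delta$, where $\delta$ is the largest absolute value of the degree of a switch.

\medskip
The first way to build a scaffold uses disjoint copies of segments.

\begin{lemma}\label{disjoint}
Let $J_0\supset\dots\supset J_{16}$ be segments. Let $t_1,\dots,t_{16},g\in\Gamma$ satisfy $t_iJ_i\subset J_{i-1}\setminus J_i$, $\deg t_i\le0$ and $gJ_0\subset J_{16}$. Then there is a scaffold of cost at most $\deg g+4\sum|\deg t_i|$.
\end{lemma}

\paragraph{Proof.} For $1\le k\le5$, the eight elements $t_{3k-2}^at_{3k-1}^bt_{3k}^c$ with $a,b,c\in\{0,1\}$ map $J_{3k}$ onto disjoint subsegments of $J_{3k-3}$. Among the middle four, let $s_k$ be one with shortest image. Put $G_k=s_1\cdots s_kJ_{3k}$ and $C=G_5$.

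The switches are the elements $s_1\cdots s_{k-1}s\,(s_1\cdots s_k)^{-1}$, where $s$ is one of the two leftmost or two rightmost of the eight. The loops are $s_1\cdots s_5g$ and $s_1\cdots s_5t_{16}g$. They have degree at most $\deg g$, and map $G_0=J_0$ onto disjoint subsegments of $C$. Finally $|C|\le|G_0|/4$, which gives the required contraction. $\Box$

\medskip
The second way uses one element with a long orbit inside a segment.

\begin{lemma}\label{orbit}
There is an absolute constant $N\ge100$ with the following property. Let $g$ be a loop on a segment $I$, with fixed point $p$. Let $v\in\Gamma$ be increasing and of nonzero degree, and suppose that it maps a subsegment $I'\subset I$ into $I$. Suppose that $p,vp,\dots,v^Np$ are distinct points of $I'$, and that $I'$ contains the part of $I$ on the other side of $p$ from $vp$. Then there is a scaffold of cost at most $\deg g+7N|\deg v|$.

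In particular, this holds whenever $v$ is an increasing loop on $I$ that does not fix $p$.
\end{lemma}

\paragraph{Proof.} Choose positive integers $r<r_5<\dots<r_0$ such that
$$r_{k-1}=r_k+2r+1,\qquad \theta r+1\le r,\qquad \theta r_0+1\le r_5.$$
This is possible by taking first $r$ and then $r_5$ large. Put $R=2r_0$, and fix an integer $N\ge r_0+(R+1)/(1-\theta)$.

Let $\Lambda=\lambda^{|\deg v|}$. Replace $g$ by its least positive power of degree at least $4N|\deg v|$. This increases $\deg g$ by at most $4N|\deg v|$, and now $\mu=\lambda^{-\deg g}$ satisfies $\mu\le\Lambda^{-4N}$.

The affine map of $v$ lies in a one-parameter group of affine maps. We use the time $\tau$ along the orbit of $p$ as a coordinate, so that $p$ is $\tau=0$ and $v$ is $\tau\mapsto\tau+1$. Write $\langle a,b\rangle$ for the interval $a\le\tau\le b$. On $\langle-N,N\rangle$ the derivative of the abscissa with respect to $\tau$ varies by a factor of at most $\Lambda^{2N}$. We regard subintervals of $\langle0,N\rangle$ as subsegments of $I'$.

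We first show that $\mu\le0.99$, by the commutator argument familiar from the Zassenhaus--Margulis lemma. Suppose not, and identify $\langle0,N\rangle$ affinely with $[0,1]$, with $p=0$. The element $\gamma=g^2$ maps this segment onto $[0,\mu^2]$, and $v$ maps $\langle0,N-1\rangle$ onto $\langle1,N\rangle$. Since $\Lambda^{4N}<1/0.99$, each of $\gamma^{\pm1},v^{\pm1}$ maps $[0.03,0.97]$ into $[0,1]$, moving points by less than $0.021$. So every word of length at most $20$ in $\gamma,v$ maps $[0.49,0.51]$ into $[0,1]$.

The commutator $c=[\gamma,v]$ acts on abscissas by a nonzero translation, and $c'=\gamma c\gamma^{-1}$ acts by $\mu^2$ times that translation. Hence $[c,c']$, a word of length $20$, fixes $[0.49,0.51]$ pointwise and is trivial. Thus $c$ and $c'$ have the same infinite cyclic centralizer in the free group $\pi$, and $\gamma$ normalizes it. This forces $c'=c^{\pm1}$, which is impossible since $\mu<1$.

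It follows that $\mu\Lambda^{2N}\le\sqrt\mu\le\theta$. In the coordinate $\tau$, the affine map of $g$ is therefore a $\theta$-Lipschitz map of $\langle-N,N\rangle$ to itself that fixes $0$. Put $g_0=v^Rg$ and $g_1=v^{R+1}g$. Both map the segment $\langle0,N\rangle$ into $I$: as $\theta N+R+1\le N$, the successive images to which $v$ is applied all lie in $I'$. The fixed point $\tau_*$ of $g_0$ satisfies $|\tau_*-R|\le\theta|\tau_*|$, so $r_0\le\tau_*\le N-r_0$. Define
$$G_k=\langle\tau_*-r_k,\tau_*+r_k\rangle,\qquad C=\langle\tau_*-r,\tau_*+r\rangle.$$
By the choice of $r$ and $r_k$, both $g_0$ and $g_1$ map $G_0$ into $G_5$ and $C$ into $C$. They agree nowhere on $G_0$, and they multiply lengths by at most $\mu\Lambda^{R+1}\le\theta$. The switches for $C\cup G_k^\pm$ are $v^{\mp(r_k+r)}$ and $v^{\mp(r_k+r+1)}$. The cost exceeds the original degree of $g$ by at most
$$(4N+R+1+4r_0)|\deg v|\le7N|\deg v|.\qquad\Box$$

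\begin{corollary}
Scaffolds exist.
\end{corollary}

\paragraph{Proof.} Choose lifts of two periodic points that are opposite corners of a small rectangle in $U$ with horizontal and vertical sides. Each is fixed by an increasing element of positive degree. These elements are loops, with different fixed points, on the segment of leaves crossing the rectangle. Apply Lemma \ref{orbit}. $\Box$

\section{Scaffolds of least cost}

Costs are positive integers, so there is a scaffold of least cost $P$. Fix one. Since $P-2\delta\ge P/2$, we can replace $g_0$ and $g_1$ by positive powers so that
\begin{equation}\label{normal}
P/4\le\deg g_i\le P-2\delta\qquad(i=0,1).
\end{equation}
We work with the resulting scaffold from now on, and $P$ continues to denote the least cost. Note that $\lambda^{-P}\le\theta$.

\paragraph{Levels.} An \textit{itinerary} is a sequence $(\epsilon_1,\epsilon_2,\dots)$ in $\{0,1\}$. It determines a point $x=\bigcap_q g_{\epsilon_1}\cdots g_{\epsilon_q}C$. Let $\Omega$ be the set of these points. Whenever we use a point of $\Omega$ we fix an itinerary for it. For $t=5q+k$ with $0\le k\le4$, put
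$$w_t(x)=g_{\epsilon_1}\cdots g_{\epsilon_q},\qquad G_t(x)=w_t(x)G_k.$$
The segments $G_t(x)$ decrease to $x$. If $X\subset G$ is a segment with endpoint $x$, its \textit{level} is the largest $t$ with $X\subset G_t(x)$.

The switches let us map such segments into one another with exact control of the degree.

\begin{lemma}\label{closing}
Let $x,y\in\Omega$. Let $X'\subset X\subset G$ be segments with endpoint $x$ and equal levels, and let $Y'\subset Y\subset G$ be segments with endpoint $y$ and equal levels. Then:
\begin{enumerate}
\item $X\two X'$ in degree at most $P$.
\item There are integers $p,p'$ with $p+p'\le2P$ such that $Y\two X'$ in degree at most $p$ and $X\two Y'$ in degree at most $p'$.
\end{enumerate}
\end{lemma}

\paragraph{Proof.} For an integer $t$, a \textit{half} or \textit{side at $t$} means a half or side of $G_k$, where $0\le k\le4$ and $k\equiv t\pmod5$. Let $a$ and $b$ be the levels of $X$ and $Y$. Then $w_a(x)^{-1}$ maps $X$ into a half at $a$. The segment $X'$ runs from the point $x\in w_{a+1}(x)C$ past an end of $G_{a+1}(x)$, so $w_{a+1}(x)$ maps one of the sides at $a+1$ into $X'$. The same holds for $Y$, $Y'$ and $b$.

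A \textit{step} maps a half at $t$ into a half at $t-1$, as follows. If $5$ divides $t$, first apply $g_0$, which maps a half of $G_0$ into a half of $G_5$. Then, in all cases, apply either the identity or a switch.

For every $n\ge2$, we can map a given half at $t+n$ into a given side at $t$ by $n$ steps, using at most two switches. We use a switch in the last step, and use one in the step before it if this is needed to arrive on the correct side. The two choices of the last switch give maps that agree nowhere.

For (1), apply $w_a(x)^{-1}$, take four steps from $a+5$ to $a+1$, and apply $w_{a+1}(x)$. The difference $\deg w_{a+1}(x)-\deg w_a(x)$ is the degree of $g_0$ or $g_1$ if $5$ divides $a+1$, and is zero otherwise. Exactly one of $a+1,\dots,a+5$ is divisible by $5$. By (\ref{normal}), the total degree is at most $(P-2\delta)+2\delta$.

For (2), choose $n,n'\in\{2,\dots,6\}$ with $n\equiv b-a-1$ and $n'\equiv a-b-1\pmod5$. Map $Y$ into $X'$ by $w_b(y)^{-1}$, then $n$ steps, then $w_{a+1}(x)$. Map $X$ into $Y'$ in the same way, with $n'$ steps. The number $n+n'+2$ is a multiple of $5$ and is at most $14$, so it is at most $10$. Counting as before, the sum of the two degrees involves $(n+n'+2)/5\le2$ of the loops $g_0,g_1$ and at most four switches. So it is at most $2P$, for all choices of the switches. $\Box$

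\paragraph{Definition.} Let $\kappa\ge1$. An element $u\in\Gamma$ is a \textit{$\kappa$-conflict} if there are $x,y\in\Omega$ and a segment $I$ with endpoints $x$ and $uy$, such that both $I$ and $u^{-1}I$ lie in $G$ and have length at least $\lambda^{-\kappa P}|G|$.

\begin{proposition}\label{few}
The degrees of the $\kappa$-conflicts take at most $D(\kappa)$ values, where $D(\kappa)$ depends only on $\kappa$.
\end{proposition}

\paragraph{Proof.} Suppose that we have a finite family of $\kappa$-conflicts $u_i$ with distinct degrees $j_i$, and with associated data $x_i,y_i,I_i$. We show that if the family is large enough in terms of $\kappa$, then there is a scaffold of cost less than $P$. We will pass to subfamilies several times. Each time the size of the subfamily tends to infinity with the size of the family, at a rate that depends only on $\kappa$.

\textit{Common endpoints.} Choose $q$ with $\theta^{q/4-\kappa}\le1/10$. By (\ref{normal}), a product of $q$ of the loops $g_0,g_1$ maps $G$ onto a segment of length at most $\lambda^{-\kappa P}|G|/10$. We may assume that the itineraries of the $x_i$ share their first $q$ terms, and that all the $I_i$ leave $x_i$ in the same direction. We assume the same for the $y_i$ and the segments $u_i^{-1}I_i$.

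Let $x$ be the point $x_i$ that lies furthest in the common direction, and define $y$ in the same way. Then $x$ lies in the first tenth of every $I_i$, and $u_iy$ lies in the last tenth. Let $X_i\subset I_i$ be the segment from $x$ to $u_iy$, and let $Y_i=u_i^{-1}X_i$. The $X_i$ are nested segments with endpoint $x$, and the $Y_i$ are nested segments with endpoint $y$. All have level less than $5q$. So we may assume that the $X_i$ have equal levels, and that the $Y_i$ have equal levels. The elements $u_iu_l^{-1}$ are increasing.

We have $|X_i|/|Y_i|=\lambda^{-j_i}$ and $|j_i|\le\kappa P$. By the pigeonhole principle and the Erd\H os--Szekeres theorem we may assume that
$$j_1<\dots<j_n,\qquad s:=j_n-j_1\le\frac{P}{9N},\qquad n-1=8N\cdot16\cdot(4N+2),$$
and that both sequences $|X_i|$ and $|Y_i|$ are weakly monotone. Since $|X_i|/|Y_i|$ strictly decreases, it is impossible that the first sequence increases and the second decreases. There is a symmetry that exchanges $x$ with $y$, inverts the $u_i$ and reverses their order. Up to this symmetry there are two cases.

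\medskip
\textit{Case 1: $X_1\supset\dots\supset X_n$ and $Y_1\subset\dots\subset Y_n$.} For $i>1$ the element $u_iu_1^{-1}$ maps $X_1$ into $X_i$. It is an increasing loop on $X_1$ of degree at most $s$. If two of these loops have different fixed points, Lemma \ref{orbit} gives a scaffold of cost at most $(1+7N)s<P$. So we may assume that they have a common fixed point $c$, which lies in $X_n$.

Choose $i$ with $j_{i+1}-j_i\le s/(n-1)$, and put $v=u_{i+1}u_i^{-1}$. This is an increasing loop on $X_i$ that fixes $c$. Hence it is a loop on $X_n$.

By Lemma \ref{closing}(2), $Y_n\two X_n$ in degree at most $p$ and $X_1\two Y_1$ in degree at most $p'$, where $p+p'\le2P$. Composing with $u_n^{-1}$ and $u_1$, we get $X_n\two X_n$ in degree at most $p-j_n$ and $Y_1\two Y_1$ in degree at most $p'+j_1$. These bounds add up to at most $2P-s$. The symmetry preserves Case 1, so we may assume from the outset that the first bound is at most $P-s/2$. One of the two resulting loops on $X_n$ does not fix $c$. Applying Lemma \ref{orbit} to it and to $v$, we get a scaffold of cost at most
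$$P-\frac s2+\frac{7Ns}{n-1}<P.$$

\textit{Case 2: $X_1\supset\dots\supset X_n$ and $Y_1\supset\dots\supset Y_n$.} For $i\le l$ put $v_{il}=u_iu_l^{-1}$. This element has degree $j_i-j_l\le0$. It maps $X_l$ onto the subsegment of $X_i$ that ends at $u_iy$ and has relative length $|Y_l|/|Y_i|$. By Lemma \ref{closing}(1), $X_1\two X_n$ in degree at most $P$. Precomposing with $v_{1i}$ and postcomposing with $v_{ln}$ gives
\begin{equation}\label{short}
X_i\two X_l\quad\text{in degree at most }P-s+(j_l-j_i).
\end{equation}

Divide the index interval $[1,n]$ into $8N$ intervals of equal length. On one of them $j_i$ increases by at most $s/(8N)$. Divide this one at indices $i_0<\dots<i_{16}$ into sixteen intervals of length $2E$, where $E=2N+1$.

If $v_{i_{k-1}i_k}X_{i_k}$ is disjoint from $X_{i_k}$ for every $k$, then Lemma \ref{disjoint} and (\ref{short}) give a scaffold of cost at most $P-s+5s/(8N)<P$.

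Otherwise there is a $k$ for which $A=|X_{i_k}|/|X_{i_{k-1}}|$ and $B=|Y_{i_k}|/|Y_{i_{k-1}}|$ satisfy $A+B\ge1$. Of the $2E$ indices $i\in[i_{k-1},i_k)$, fewer than $E$ have $|X_{i+1}|/|X_i|<A^{1/E}$, and fewer than $E$ have $|Y_{i+1}|/|Y_i|<B^{1/E}$. So for one of these indices, the ratios $\alpha=|X_{i+1}|/|X_i|$ and $\beta=|Y_{i+1}|/|Y_i|$ satisfy
$$\alpha^E+\beta^E\ge1.$$
Identify $X_i$ with $[0,1]$, with $x=0$. Then $v=v_{i,i+1}$ maps $[0,\alpha]$ onto $[1-\beta,1]$. By (\ref{short}) there is a loop $g$ on $X_i$, of degree at most $P-s+s/(8N)$, whose fixed point $p$ is not fixed by the affine map of $v$.

After reflecting $[0,1]$ and inverting $v$ if necessary, we may assume that $\beta\ge\alpha$. Then
$$v^E(0)=(1-\beta)\sum_{l<E}(\beta/\alpha)^l\le\frac{E(1-\beta)\beta^{E-1}}{\alpha^{E-1}}\le\frac{1-\beta^E}{\alpha^{E-1}}\le\alpha.$$
If $p<v^{N+1}(0)$, then $p<vp<\dots<v^Np$ all lie in $[0,\alpha]$. If $p\ge v^{N+1}(0)$, then $p>v^{-1}p>\dots>v^{-N}p$ all lie in $[1-\beta,1]$. So Lemma \ref{orbit} applies either to $v$ with $I'=[0,\alpha]$, or to $v^{-1}$ with $I'=[1-\beta,1]$. It gives a scaffold of cost at most
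$$P-s+(1+7N)\frac{s}{8N}<P.$$

In every case we have contradicted the minimality of $P$. $\Box$

\section{Floer homology and the action on character varieties}

\paragraph{Sutured manifolds from arcs.} Let $F$ be a diffeomorphism of $S$ that is the identity near $\partial S$. Let $\alpha_1,\dots,\alpha_k$ and $\beta_1,\dots,\beta_k$ be two families of pairwise disjoint properly embedded arcs, with $4k$ distinct endpoints. For each arc, attach a band to $S$ at its two endpoints, so as to obtain an oriented surface $\Sigma$. Close up each arc through its band. This gives two multicurves $\boldsymbol\alpha,\boldsymbol\beta\subset\Sigma$. Extend $F$ by the identity.

Let $M_n$ be the balanced sutured manifold with Heegaard diagram $(\Sigma,\boldsymbol\alpha,F^n\boldsymbol\beta)$. It is obtained from $\Sigma\times[-1,1]$ by attaching $2$-handles along $\boldsymbol\alpha\times\{-1\}$ and $F^n\boldsymbol\beta\times\{1\}$. Each of the $2k$ attaching curves passes once through a band that the others avoid. So they are independent in $H_1(\Sigma)$, and $H_2(M_n;\mathbb Z)=0$.

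\paragraph{The results that we use.} All Floer groups have complex coefficients. We write $SFH$ for sutured Heegaard Floer homology \cite{Juh}, $SHI$ for sutured instanton homology, and $I_*$ for instanton homology.

\begin{enumerate}
\item[(F1)] \cite[Theorem 3.2]{Iso} If $M$ is a balanced sutured manifold with $H_2(M;\mathbb Z)=0$, then $SFH(M)\cong SHI(M)$.

\item[(F2)] \cite[Section 7]{KM} Glue $T\times[-1,1]$ to $M$ along the sutures, where $T$ is a connected surface of genus at least two with a marked point $t_0$. Identify the two resulting boundary components by a diffeomorphism that respects $t_0$, to get a closed oriented manifold $Y$. Then $SHI(M)$ is a summand of $I_*(Y)$, for the $SO(3)$-bundle whose class $w_2$ is dual to the circle through $t_0$.

\item[(F3)] (Floer's exact triangle, see \cite[Theorem 2.1]{Sca}.) Let $Y_0$ and $Y_1$ be the $0$- and $1$-surgeries on a framed knot in $Y$. Suppose that $Y_0$ carries an $SO(3)$-bundle that is nontrivial on a closed oriented surface disjoint from the surgery torus. Then $\dim I_*(Y_0)\le\dim I_*(Y)+\dim I_*(Y_1)$, for suitable bundles that agree with the given one outside that torus.

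\item[(F4)] \cite{DoS} Let $\mathcal M$ be the moduli space of flat connections on the nontrivial $SO(3)$-bundle over a closed surface of genus at least two, modulo gauge transformations that lift to $SU(2)$. It is a closed symplectic manifold. A bundle automorphism covering an orientation-preserving diffeomorphism induces a symplectomorphism $\Psi$ of $\mathcal M$, and the instanton homology of its mapping torus is the fixed point Floer homology of $\Psi$. In particular, its dimension is at most the number of fixed points of any map that is Hamiltonian isotopic to $\Psi$ and has only nondegenerate fixed points.
\end{enumerate}

The usual conventions for $I_*$ differ by a factor of two in dimension, which does not affect growth rates. We also use two facts about entropy.

\begin{enumerate}
\item[(E1)] \cite{Yom} For a $C^\infty$ diffeomorphism of a closed manifold, the exponential growth rate of the volumes of the iterates of a compact smooth submanifold is at most the topological entropy.

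\item[(E2)] \cite[Theorem 17]{Bow} Passing to a factor decreases entropy by at most the supremum of the entropies of the fibers. In particular, entropy is unchanged if the fibers are finite, or are the orbits of a compact group that commutes with the map.
\end{enumerate}

The deduction of entropy bounds from Floer homology by integral geometry and (E1) is well known; see \cite{FS,CGG}. In our setting it gives the following.

\begin{proposition}\label{floer}
In the notation above,
$$\limsup_{n\to\infty}\frac1n\log\dim SFH(M_n)\le\etop(F,SU(2)).$$
\end{proposition}

\paragraph{Proof.} Let $\widehat\Sigma=\Sigma\cup T$, and extend $F$ to it by the identity. Neither $\boldsymbol\alpha$ nor $\boldsymbol\beta$ separates $\widehat\Sigma$. So there is an orientation-preserving diffeomorphism $\psi$ that fixes $t_0$ and maps $\boldsymbol\beta$ to $\boldsymbol\alpha$. Use the map induced by $\psi F^{-n}$ to close up $M_n$ as in (F2). The resulting manifold is obtained from the mapping torus of $\psi F^{-n}$ by surgery on the $k$ curves $\boldsymbol\alpha$ in a fiber, with the framing given by the fiber. The bundle is nontrivial on any other fiber.

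Apply (F3) to each of the $k$ curves. A $1$-surgery composes the monodromy with a Dehn twist. So, by (F1) and (F2), $\dim SFH(M_n)$ is bounded by the sum of the dimensions of the instanton homologies of $2^k$ mapping tori. Let $\mathcal M$ be the moduli space of $\widehat\Sigma$, and write $F$ also for the induced map of $\mathcal M$. The symplectomorphisms that (F4) associates to these mapping tori have the form $\Theta F^{-n}$. Here $\Theta$ accounts for $\psi$, the Dehn twists and the action of $H^1(\widehat\Sigma;\mathbb Z/2)$. It belongs to a finite set that does not depend on $n$.

Choose a smooth family of Hamiltonian diffeomorphisms $\chi_s$ of $\mathcal M$, with $s$ in a closed ball $B$, such that $s\mapsto\chi_s(b)$ is a submersion for every $b\in\mathcal M$. The compact manifold $\{(s,a,b):\chi_s(b)=a\}$ submerses to $\mathcal M\times\mathcal M$. So for any diffeomorphism $\Psi$, the preimage of its graph is a manifold of dimension $\dim B$, whose volume is at most a fixed constant times the volume of the graph. The fiber of this manifold over $s\in B$ is the fixed set of $\chi_s\Psi$. If $s$ is a regular value, these fixed points are nondegenerate. By Sard's theorem and the area formula, for some regular value their number is at most a fixed constant times the volume of the graph. With (F4), this gives
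$$\dim SFH(M_n)\le\mathrm{const}\cdot\mathrm{vol}\big(\text{graph of }F^n\text{ in }\mathcal M\times\mathcal M\big),$$
with a constant independent of $n$. Apply (E1) to $\mathrm{id}\times F$ and the diagonal. The growth rate of $\dim SFH(M_n)$ is then at most the entropy of $F$ on $\mathcal M$.

It remains to compare $\mathcal M$ with $\X(S,SU(2))$. Choose a base point on each component of $\partial S$, and let $\mathcal R$ be the space of $SU(2)$ representations of the fundamental groupoid of $S$ on these points. The character variety is the quotient of $\mathcal R$ by a power of $SU(2)$ that commutes with $F$. By (E2), the entropy of $F$ on $\mathcal R$ is $\etop(F,SU(2))$.

Let $\mathcal R'$ be the corresponding space for the complement of $\mathrm{int}(S)\cup\{t_0\}$ in $\widehat\Sigma$. Consider the pairs in $\mathcal R\times\mathcal R'$ that agree along $\partial S$ and have holonomy $-1$ around $t_0$. They form a closed set, invariant under $F\times\mathrm{id}$, and $\mathcal M$ is a factor of it. So the entropy on $\mathcal M$ is at most $\etop(F,SU(2))$. $\Box$

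\section{Proof of Theorem 1}

\subsection{The upper bound}

\begin{proposition}[the upper bound]\label{upper}
There is an absolute constant $c_2$ such that $\etop(f,SU(2))\le c_2\,t(f)$.
\end{proposition}

\paragraph{Proof.} Let $\mathcal E$ be the set of edges of the graph dual to an ideal triangulation, and orient them. The character variety is a quotient of the space $SU(2)^{\mathcal E}$ of edge holonomies. A flip changes the dual graph by sliding two half-edges along one edge. This multiplies their holonomies by the holonomy of that edge or its inverse. So a flip lifts to the product of an identity map with one of finitely many diffeomorphisms of $SU(2)^j$, $j\le3$. In the product metric, its derivative has norm at most an absolute constant $e^{c_2}$ on the exterior algebra of the tangent space.

An isomorphism of graphs permutes and inverts coordinates, so it acts by an isometry. Hence $f$ lifts to a diffeomorphism of $SU(2)^{\mathcal E}$ whose derivative has norm at most $e^{c_2t(f)}$ on the exterior algebra. Ruelle's inequality \cite{Rue} and the variational principle give the result. $\Box$

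\subsection{The lower bound}

\begin{proposition}[the lower bound]\label{lower}
There is an absolute constant $c_1>0$ such that every fully punctured pseudo-Anosov class satisfies $\etop(f,SU(2))\ge c_1$.
\end{proposition}

We first translate Proposition \ref{few} into a statement about the flat surface. A \textit{rectangle} in $S^\circ$ is a locally isometric map to $S^\circ$ from a closed nondegenerate Euclidean rectangle, taking its sides to horizontal and vertical arcs.

\begin{lemma}\label{lanes}
There is an absolute constant $D$ such that, for every fully punctured pseudo-Anosov class, one can find the following.
\begin{enumerate}
\item An integer $m\ge1$ and a set $J\subset\{0,\dots,m-1\}$ with $|J|\ge m/(2D+1)$.
\item A compact horizontal arc $a$ and a compact vertical arc $b$ in $S^\circ$, which pass through a periodic point of least period at least $m$.
\item For each $n\ge1$, a set $Q_n\subset a\cap\phi^{nm}(b)$ of $2^n$ points, such that for distinct $i,j\in J$ no rectangle has one corner in $\phi^i(Q_n)$ and the opposite corner in $\phi^j(Q_n)$.
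\end{enumerate}
\end{lemma}

\paragraph{Proof.} We use the scaffold of Section 3. Fix an even integer $L$ with $\theta^L<1/2$, and put
$$A=g_0^Lg_1^L,\qquad B=g_1^Lg_0^L,\qquad m=\deg A=\deg B\le2LP.$$
In this proof a \textit{word} is a nonempty positive word in $A$ and $B$. Let $C_0\subset C$ be the segment between the fixed points of $g_0$ and $g_1$. Then $AC_0$ and $BC_0$ are disjoint subsegments of $C_0$. So the $2^n$ words of length $n$ map $C_0$ onto disjoint subsegments of $C_0$.

\textit{The arcs.} Let $\Delta\subset U$ be a horizontal arc representing $G$. The vertical distance from $\Delta$ to $A\Delta$ or to $B\Delta$, along the leaves they share, is at most some number $h_0$. Summing a geometric series gives the following fact, with $h=h_0/(\lambda^m-1)$.
\begin{equation}\label{height}
\text{For each word $w$, the arc $w^{-1}\Delta$ meets each leaf of $G$ within distance $h$ of $\Delta$.}
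\end{equation}

Each word $w$ preserves a leaf $\ell_w\in C_0$, and $w^{-1}$ contracts this leaf. Its fixed point in the metric completion of $\ell_w$ projects to a periodic point or to a puncture. By (\ref{height}), applied to the powers of $w$, it lies within distance $h$ of $\Delta$.

There are finitely many punctures and points of period less than $m$. The vertical arcs of length $h$ that start at them meet the projection of $\Delta$ in a finite set. But there are infinitely many leaves $\ell_w$. So some word $W$ fixes a point $z\in\ell_W$ whose projection has least period at least $m$.

Put $\ell=\ell_W$, and let $H$ be the horizontal leaf through $z$. For large $k$, the leaf $H$ crosses all of the short segment $W^kG$. Since $WH=H$, it crosses all of $G$. We now take $\Delta\subset H$, and adjust $h$ accordingly. Let $V\subset\ell$ be an arc containing all points within distance $h$ of $z$. By (\ref{height}), $wV$ meets $\Delta$ for every word $w$.

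Let $a$ and $b$ be the projections of $\Delta$ and $V$. Let $Q_n$ consist of the projections of the points $\Delta\cap wV$, for the words $w$ of length $n$. These points are distinct, because the leaves $w\ell$ are distinct and $\Delta$ projects injectively.

\textit{The shifts.} Each side of $G$ contains the corresponding side of $G_1$, and the image of the opposite half of $G_1$ under a switch. Also $G_1\supset g_0G$. So each side of $G$ has length at least
$$\rho=\tfrac12\lambda^{-2P}|G|.$$

Suppose that $0\le i,j<m$, and that a rectangle has opposite corners in $\phi^i(Q_n)$ and $\phi^j(Q_n)$. Apply $\phi^{-i}$ and lift to $U$. We obtain an element $u\in\Gamma$ of degree $j-i$, and a rectangle whose horizontal sides lie on $H$ and $uH$. Its vertical sides lie on leaves $x$ and $uy$, where $x$ and $y$ are images of $\ell$ under words. So $x$ and $y$ belong to $\Omega$, with itineraries made of the blocks $A$ and $B$. Let $I$ be the segment of leaves crossing the rectangle. Both $I$ and $u^{-1}I$ are represented by arcs of $H$.

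Apply a large power of $W$ to $x$, $y$ and $I$, and conjugate $u$ by it. We may then assume that $I$ and $u^{-1}I$ have length at most $\rho$, and hence lie in $G$. Let $r\ge0$ be the largest integer for which both lengths are at most $\lambda^{-rm}\rho$. Let $w$ and $w'$ be the products of the first $r$ blocks in the itineraries of $x$ and $y$. Then $I\subset wG$ and $u^{-1}I\subset w'G$.

The segments $w^{-1}I$ and $w'^{-1}u^{-1}I$ therefore lie in $G$. The longer has length greater than $\lambda^{-m}\rho$, and the ratio of their lengths is at most $\lambda^m$. So both have length at least $\lambda^{-2m}\rho$. Since $m\le2LP$ and $\lambda^{-LP}<1/2$, this is at least $\lambda^{-\kappa P}|G|$ for $\kappa=5L+2$. Thus $w^{-1}uw'$ is a $\kappa$-conflict of degree $j-i$.

By Proposition \ref{few}, $j-i$ belongs to a set of at most $D=D(\kappa)$ integers, which does not depend on $n$. A greedy choice gives a set $J$ of size at least $m/(2D+1)$ in which no two distinct elements have such a difference. $\Box$

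\paragraph{Proof of Proposition \ref{lower}.} Take the data of Lemma \ref{lanes}. Choose a short initial arc $\sigma$ of a vertical separatrix, and a short initial arc $\sigma'$ of a horizontal separatrix. We take them disjoint from each other and from the arcs $\phi^j(a)$ and $\phi^j(b)$, $j\in J$, and with free ends that do not lie on the leaves of these arcs.

For $j\in J$, extend $\phi^j(a)$ along its leaf in both directions until it first meets $\sigma$, and call the result $\alpha_j$. In the same way extend $\phi^j(b)$ until it first meets $\sigma'$, and call the result $\beta_j$. By Lemma \ref{lanes}(2), the $\alpha_j$ lie on distinct leaves, so they are pairwise disjoint. The same holds for the $\beta_j$.

Choose $n_0$ such that $\phi^{n_0m}$ preserves every separatrix, and let $n$ be a multiple of $n_0$. Replace the punctures by boundary circles, and cut along $\sigma$ and $\phi^{nm}(\sigma')\subset\sigma'$. The result is a copy of $S$. In it the $\alpha_j$ and the $\phi^{nm}(\beta_j)$ are properly embedded arcs, which end in two disjoint intervals of the boundary.

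Shrinking the cuts into the boundary identifies these copies of $S$ for different $n$. Under this identification the arcs $\phi^{nm}(\beta_j)$ become $F^{n/n_0}(\beta_j)$, up to an isotopy that keeps their ends in their interval. Here $F$ is a fixed representative of $f^{n_0m}$ that is the identity near $\partial S$. After attaching bands, we therefore have a Heegaard diagram for the manifold $M_{n/n_0}$ of Section 4, with $k=|J|$. It is admissible because $H_2(M_{n/n_0})=0$.

A region of this diagram that does not meet the boundary is a flat surface with horizontal and vertical sides and convex right-angled corners. It has no singular points, because $f$ is fully punctured. By the Gauss--Bonnet theorem and the absence of closed leaves, it is a rectangle. So the diagram is \textit{nice} in the sense of Sarkar and Wang. For a nice diagram, only embedded bigons and rectangles disjoint from the boundary contribute to the differential (\cite{SaW}; see \cite{Juh2} for the sutured case). There are no flat bigons. Hence a generator can be the source or the target of a nonzero term of the differential only if two of its points are opposite corners of a rectangle in $S^\circ$.

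Now choose any points $q_j\in Q_n$, for $j\in J$. Since $\phi^j(q_j)\in\alpha_j\cap\phi^{nm}(\beta_j)$, the tuple $(\phi^j(q_j))_{j\in J}$ is a generator of the sutured Floer complex. By Lemma \ref{lanes}(3), it is neither a source nor a target. These generators span a direct summand of the complex with zero differential, so
$$\dim SFH(M_{n/n_0})\ge2^{n|J|}.$$
Proposition \ref{floer} now gives
$$n_0m\,\etop(f,SU(2))=\etop(F,SU(2))\ge n_0|J|\log2.$$
We can therefore take $c_1=(\log2)/(2D+1)$. $\Box$

\paragraph{Proof of Theorem 1.} For $SU(2)$, combine Propositions \ref{upper} and \ref{lower}. If the identity component of $K$ is non-abelian, then there is a homomorphism $SU(2)\to K$ with finite kernel. Represent $f$ by an automorphism of $\pi$. The induced map $\mathrm{Hom}(\pi,SU(2))\to\mathrm{Hom}(\pi,K)$ is equivariant and has finite fibers. Apply (E2) to this map onto its image, and to the two quotients by conjugation. This gives $\etop(f,K)\ge\etop(f,SU(2))\ge c_1$. $\Box$

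\end{document}
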